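# Canonizing graphs of bounded rank-width in logarithmic space and in fixed-parameter time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a canonical labeling of an $n$-vertex graph of rank-width at most $k$ can be computed in space $O_k(\log n)$. We also show that one can be computed in time $f(k)\,n^{O(1)}$. Thus graph isomorphism is $\mathsf L$-complete for every fixed bound $k\ge1$ on the rank-width, and it is fixed-parameter tractable parameterized by rank-width or clique-width. The previous bounds were $\mathsf{TC}^2$ for canonization, $\mathsf{TC}^1$ for isomorphism, and time $n^{O(k)}$ for both.

## 1. Introduction

A *canonical labeling* numbers the vertices of each input graph so that isomorphic inputs become identical.

**Previous results.** Grohe and Schweitzer [GS] gave the first polynomial-time isomorphism test for graphs of rank-width at most $k$. Grohe and Neuen [GN] obtained isomorphism testing and canonization in time $n^{O(k)}$, by bounding the Weisfeiler–Leman dimension by $3k+4$. Kalampakas [Kal] recently lowered the dimension to $3k+1$, which gives an isomorphism test running in time $O(n^{3k+2}\log n)$. Levet, Rombach and Sieger [LRS] showed that, for fixed $k$, isomorphism is in $\mathsf{TC}^1$ and canonical labeling is in $\mathsf{TC}^2$. To our knowledge these are the best known bounds for this class.

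Levet, Rombach and Sieger ask whether the isomorphism problem is $\mathsf L$-complete, and whether it is fixed-parameter tractable. For the more restrictive parameter treewidth, these statements are theorems of Elberfeld and Schweitzer [ES] and of Lokshtanov, Pilipczuk, Pilipczuk and Saurabh [LPPS], respectively.

**New results.** We answer both questions affirmatively.

**Theorem 1.** *For $n$-vertex, possibly vertex-colored, graphs of rank-width at most $k$:*

- *(a) for each fixed $k$, a canonical labeling can be computed in deterministic space $O(\log n)$;*
- *(b) a canonical labeling can be computed in deterministic time $f(k)\,n^c$, where $f$ is computable and $c$ is an absolute constant.*

Rank-width is at most clique-width [OS], so the theorem also holds for clique-width. Recall that $\mathsf L\subseteq\mathsf{AC}^1\subseteq\mathsf{TC}^1\subseteq\mathsf{TC}^2$. Parts (a) and (b) use different implementations of one construction. In both, the dependence on $k$ is very large and we do not optimize it.

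**Corollary 2.** *Fix $k\ge1$. Graphs of rank-width at most $k$ can be recognized in logspace, and their isomorphism problem is $\mathsf L$-complete. On these graphs, logspace also suffices to compute a rank decomposition of bounded width, and to evaluate any fixed sentence of counting monadic second-order logic with quantification over vertex sets.*

Both results rest on a decomposition theorem. For $W\subseteq Z\subseteq V=V(G)$, let $\rho_Z(W)$ be the $\mathbb F_2$-rank of the adjacency matrix between $W$ and $Z\setminus W$. Write $\rho=\rho_V$. The *width* of a partition of $Z$ is the maximum of $\rho_Z$ over all unions of its parts.

A *scheme* on $Z$ is a rooted unordered tree whose nodes $x$ carry nonempty sets $V_x$, with $Z$ at the root. Every internal node has one of two kinds.

- At a *partition node* $x$, the sets of the children partition $V_x$.
- At a *choice node* $x$, every child carries the set $V_x$.

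The *width* of a scheme is the maximum of all values $\rho(V_x)$ and of the widths of its partitions. The *multiplicity* $\mu(x)$ is the product, over the choice nodes strictly above $x$, of their numbers of children. A construction is *invariant* if it commutes with isomorphisms of its input data.

**Theorem 3.** *Every graph $G$ of rank-width at most $k$ can be assigned, invariantly, a scheme on $V(G)$ of width $O_k(1)$ and depth $O_k(\log n)$, in which all leaves are singletons and all multiplicities are at most $n$. The scheme has at most $n^2$ leaves. It can be computed within either resource bound of Theorem 1.*

**The idea.** We consider the least order $t$ at which a piece $X$ has a reasonably balanced cut. Balanced cuts of this order uncross like minimum cuts. We show that they split $X$ without any choice, unless they are arranged around a long cycle. In that case we choose a position on the cycle. We arrange that, if there are $m$ options, every resulting piece has size at most $|X|/m$. The numbers of options then telescope to at most $n$, independently of $k$.

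**Borrowed ideas.** The description of low-rank sets in Lemma 4 is a logspace version of results in [BPPSS, OSo]. Its proof uses the degree-threshold idea of [GN]. Partitions of bounded width play a similar role in [GS]. Lemma 9 adapts the splitting step of [OS]. It takes all optimal splits at once, as in [LPPS], and uncrosses them in the spirit of [FK]. Short descriptions of pieces are used as in [EJT]. Paying for choices by a decrease in size goes back to [Lin, ES]. Flowers and their division into anemones and daisies come from [OSW, AO, CW], and we prove all that we need about them. Flowers also appear in Siebertz's recent construction of clique expressions by nondeterministic MSO transductions [Sie], which we do not use.

## 2. Preliminaries

Throughout, $k\ge1$, the graph $G$ has rank-width at most $k$, and $A$ is its adjacency matrix over $\mathbb F_2$. Input colors are ignored until Section 8. Empty parts of partitions are always omitted.

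The function $\rho_Z$ is symmetric and submodular [OS]. Consequently
$$\rho_Z(U\setminus W)+\rho_Z(W\setminus U)\le\rho_Z(U)+\rho_Z(W),\tag{1}$$
and each of $U\cup W$, $U\cap W$, $U\setminus W$ has value at most $\rho_Z(U)+\rho_Z(W)$. For $W,Z'\subseteq Z$ we also have
$$\rho_{Z'}(W\cap Z')\le\rho_Z(W),\qquad \rho(W)\le\rho_Z(W)+\rho(Z).$$

We use two more standard facts.

**Balanced cuts.** If $B\subseteq Z\subseteq V$ and $|B|\ge2$, then some $Y\subseteq Z$ satisfies $\rho_Z(Y)\le k$ and $|B\cap Y|,|B\setminus Y|\ge|B|/3$. It is given by a suitable edge of a rank decomposition of $G[Z]$.

**Schur complements.** Let $I,J$ be disjoint $j$-element sets with $A[I,J]$ invertible, where $j=0$ is allowed. A submatrix of $A$ containing $A[I,J]$ has rank $j$ if and only if all its entries satisfy
$$A[u,v]=A[u,J]\,A[I,J]^{-1}A[I,v].\tag{2}$$

The *twin classes* of $Z$ group its vertices by their neighborhoods in $V\setminus Z$. There are at most $2^{\rho(Z)}$ of them.

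A set *separates* two vertices if it contains exactly one of them. The *atoms* of a family of subsets of $Z$ are the classes of vertices of $Z$ that no member separates.

A *lattice* on $Z$ is a family of subsets that contains $\emptyset$ and $Z$ and is closed under union and intersection. Its *width* is the maximum of $\rho_Z$ on its members. We represent a lattice by its preorder: $u\preceq v$ if every member containing $v$ contains $u$. The members are exactly the down-sets of $\preceq$.

*Bounded* means bounded by a computable function of $k$ and of any bounds assumed in the statement at hand. *Efficient* means both that there is a logspace algorithm for fixed $k$, and that there is an algorithm running in time $f(k)n^{O(1)}$. We compose only boundedly many logspace computations. Every subroutine runs on a subset of $V$ with boundedly many added vertices, so exponents in the time bound do not accumulate.

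Theorem 1 uses the following published results.

- **(E1)** Connected components of undirected graphs can be computed in logspace [Rei].
- **(E2)** Subset sum with numbers given in unary is in logspace [EJT, Kan].
- **(E3)** Given a rooted tree with labeled nodes, one can order the children of all nodes in logspace so that isomorphic inputs become isomorphic ordered trees [Lin]. Labels are encoded by the usual gadgets.
- **(E4)** For a graph of rank-width at most $k$, a clique-width expression of bounded width can be computed in time $f(k)n^{O(1)}$ [OS]. Every monadic second-order property of the graph and some vertex sets is recognized by a computable finite tree automaton, which reads the expression with the sets marked at its leaves [CMR, CE].

## 3. Finding sets of small cut-rank

A *cube* is a family $\{W_0\cup\bigcup_{i\in I}P_i: I\subseteq\{1,\dots,m\}\}$, given by pairwise disjoint sets $W_0,P_1,\dots,P_m$. Requiring some vertices to be present and others to be absent turns a cube into a cube or into the empty family.

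A *$q$-flip* of a graph with adjacency matrix $A$ is a digraph given by a coloring $c$ with at most $q$ colors and a $0/1$ matrix $F$, not necessarily symmetric. For $u\ne v$, it has an arc $u\to v$ exactly when $A[u,v]\ne F(c(u),c(v))$. A vertex set is *closed* if no arc leaves it.

**Lemma 4.** *For fixed $q$ and $r$, the following can be done in logspace.*

- *(a) Given a $q$-flip, list cubes whose union is the family of its closed sets, and decide reachability in it.*
- *(b) Given a graph, list cubes whose union is the family of its sets of cut-rank at most $r$.*

*Proof.* (a) Call color classes $C,C'$ *opposed* if $F(C,C')\ne F(C',C)$. Then exactly one of the arcs $u\to v$ and $v\to u$ is present for each $u\in C$, $v\in C'$. Write $N^+$ for out-neighborhoods. The *candidates* in a class $C$ are the sets
$$N^+(v)\cap C\qquad\text{and}\qquad\{u\in C:|N^+(u)\cap C'|<d\},$$
where $v$ is a vertex, $C'$ is a class and $0\le d\le n$.

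Let $W$ be closed and let $C,C'$ be opposed. For $u\in C\cap W$ we have $N^+(u)\cap C'\subseteq W\cap C'$. For $u\in C\setminus W$ the reverse inclusion holds. If equality holds for some $u\in C$, then $W\cap C'$ is a candidate. Otherwise $W\cap C$ is a candidate, with $d=|W\cap C'|$.

Enumerate all collections of classes that meet every opposed pair, and all choices of one candidate in each class of the collection. Each choice takes $O(\log n)$ bits. Let $S$ be the union of the chosen candidates, and let $T$ be the rest of these classes. By the previous paragraph, every closed set contains $S$ and avoids $T$ for some choice.

The digraph outside $S\cup T$ is symmetric, so (E1) gives its components. If there is an arc from $S$ to $T$, discard the choice. Otherwise, the closed sets that contain $S$ and avoid $T$ are the unions of $S$ with components, subject to two conditions. Components receiving an arc from $S$ must be included, and components sending an arc to $T$ must be excluded. This family is a cube or is empty.

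Finally, $v$ is unreachable from $u$ if and only if some listed cube has a member that contains $u$ but not $v$.

(b) Enumerate disjoint sets $I,J$ with $|I|=|J|\le r$ and $A[I,J]$ invertible. Draw an arc $u\to v$ whenever $u\neq v$ and (2) fails. This is a $4^r$-flip, with vertices colored by their adjacency to $I\cup J$. A set that contains $I$ and avoids $J$ has cut-rank $|I|$ if and only if it is closed. Every set of cut-rank at most $r$ arises in this way, so we can apply (a). ∎

**Lemma 5.** *Suppose we are given a graph $H$ of bounded rank-width, a bounded $r$, vertex sets $S,T,U$ and integers $i,j$. We can efficiently find a set $W$ of cut-rank at most $r$ in $H$ with*
$$S\subseteq W,\qquad W\cap T=\emptyset,\qquad |W|=i,\qquad|W\cap U|=j,$$
*or report that there is none.*

*Proof.* For logspace, go through the cubes of Lemma 4(b), restricted according to $S$ and $T$. Give each part $P$ the weight $(|V(H)|+1)|P|+|P\cap U|$. The two size conditions become one unary subset-sum instance, which (E2) decides. To find a solution, decide on the parts in order, storing only the remaining target.

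For the time bound, note that having cut-rank at most $r$ is a first-order property of $W$: there is no invertible submatrix of order $r+1$ across the cut. Take the expression and automaton of (E4) for the conditions that do not involve sizes. Compute bottom-up, for each subexpression, all attainable triples consisting of a state and the two counts. A solution is found by tracing back. ∎

## 4. Partitions and lattices

Let $\Pi$ be a partition of $Z$, and write $\Pi(v)$ for the part containing $v$. A coloring $c$ of $Z$ is *valid* for $\Pi$ if some matrix $M$ satisfies $A[u,v]=M(c(u),c(v))$ whenever $\Pi(u)\ne\Pi(v)$. Refinements of valid colorings are valid.

**Lemma 6.**

- *(a) A partition has bounded width if and only if it has a valid coloring with boundedly many colors.*
- *(b) The common refinement of boundedly many partitions of bounded width has bounded width.*
- *(c) Every partition has an invariant valid coloring, called its standard coloring, whose unordered classes are computable in logspace independently of $k$. If the partition has bounded width, the number of classes is bounded.*

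*Proof.* We work inside $G[Z]$.

(a) A valid coloring with $q$ colors gives width at most $q$. Conversely, let the width be $r$. Take an invertible submatrix $A[I,J]$ of order $r$ between some union of parts and its complement. Call the at most $2r$ parts meeting $I\cup J$ *special*.

If $u,v$ lie in distinct non-special parts, then some union of parts contains $I\cup\{u\}$ and avoids $J\cup\{v\}$. Hence (2) holds for $u,v$. Give each of the at most $2^r$ twin classes of each special part its own color. Color the other vertices by their adjacency to these classes. This coloring is valid.

(b) By induction it suffices to treat two partitions $\Pi,\Pi'$. Take a bounded coloring valid for both, with matrices $M,M'$. Pick one vertex of each color, and *mark* its $\Pi$-part and its $\Pi'$-part. Refine the coloring by membership in the marked parts. We claim that the result is valid for the common refinement.

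Consider new classes $C_1,D_1$ inside old classes $C,D$. If $M(C,D)=M'(C,D)$, this value gives the required adjacency. Otherwise no pair in $C\times D$ is separated by both partitions. Applied to the vertex picked in $D$, this shows that two marked parts cover $C$. So $C_1$ lies inside a marked part $P$, say $P\in\Pi$.

If $D_1\cap P=\emptyset$, all pairs in $C_1\times D_1$ have adjacency $M(C,D)$. Otherwise $D_1\subseteq P$. Then every pair separated by the common refinement is separated by $\Pi'$, and so has adjacency $M'(C,D)$. This proves the claim, and (a) applies.

(c) Say that $v$ *follows* a set $K\subseteq Z$ if the neighborhood of $v$ agrees with $K$ outside $\Pi(v)$. A *pattern* is a set followed by two vertices from different parts. These two vertices determine it, so all patterns can be listed in logspace.

Give two vertices the same color if they follow the same patterns and belong to the same patterns. If they follow no pattern, require in addition that they are twins in the same part.

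This coloring is valid. Indeed, let $u,v$ lie in different parts. If $u$ follows a pattern $K$, then $u$ and $v$ are adjacent exactly when $v\in K$, which the color of $v$ determines. The case in which $v$ follows a pattern is symmetric. If neither follows a pattern, their color classes lie in twin classes of two different parts, so adjacency between the classes is constant.

Now suppose that some valid coloring $c$, with matrix $M$, has $q$ colors. Every vertex of color $i$ follows $K_i=\{w:M(i,c(w))=1\}$. Let a pattern $K$ be followed by vertices $u,v$ of colors $i,j$ in different parts. Then $K\triangle K_i\subseteq\Pi(u)$ and $K\triangle K_j\subseteq\Pi(v)$. So $K_i\triangle K_j$ meets at most two parts, and $K\triangle K_i$ is either empty or the intersection of $K_i\triangle K_j$ with one of them. Hence there are at most $3q^2$ patterns.

If a vertex of color $i$ follows no pattern, then $K_i$ is not a pattern. So all vertices of color $i$ lie in one part, where they are twins. The standard coloring therefore has at most $q\cdot4^{3q^2}$ classes. ∎

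**Lemma 7.** *Let $\rho(Z)$ be bounded. Given a bounded set of lattices on $Z$, each of bounded width, we can invariantly and efficiently construct a scheme on $Z$ of bounded width without choice nodes. Its leaves are the atoms of the union of the lattices. A leaf $Q$ has depth at most $2+\log_2(|Z|/|Q|)$.*

*Proof.* For each lattice $L$, put $h_L(v)=|\{u:u\preceq_L v\}|$. This function is constant on the atoms of $L$, and strictly increasing along the partial order on the atoms. Hence the set $\{h_L<j\}$, together with any atoms on which $h_L=j$, is a member of $L$.

A *box* is a subset of $Z$ obtained by restricting every $h_L$ to an interval. It is a Boolean combination of boundedly many lattice members, so it has bounded cut-rank. We start with the box $Z$ and treat a box $B$ as follows.

If some $h_L$ is not constant on $B$, partition $B$ by recording, for every $L$, whether $h_L$ is below, equal to, or above its lower median on $B$. This gives boundedly many boxes. Each of them has size at most $|B|/2$ or has all $h_L$ constant.

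If all $h_L$ are constant on $B$, then the atoms of each $L$ induce a partition of $B$ of bounded width, by the first paragraph. The parts of their common refinement become leaves. This partition has bounded width by Lemma 6(b).

The depth bound follows. Each node can be found in logspace by walking from the root toward one of its vertices, storing only the endpoints of the current intervals. The construction also runs in time $f(k)n^{O(1)}$. ∎

## 5. Three operations on a piece

### 5.1 Splitting along the boundary

Let $r=\rho(Z)$ be bounded, and let $E\subseteq\mathbb F_2^Z$ be the column space of $A[Z,V\setminus Z]$. A *border* of $Z$ is a graph $H$ obtained from $G[Z]$ by adding two sets $S,T$ of $2r$ new vertices each. The neighborhood in $Z$ of each new vertex must belong to $E$. Edges between $S$ and $T$ are arbitrary, and there are no other new edges. Since $|E|=2^r$, there are boundedly many borders. Each has rank-width at most $k+4r$.

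For $W\subseteq Z$, let $g_H(W)$ be the cut-rank of $S\cup W$ in $H$. This function is submodular, so its minimizers are closed under union and intersection. Together with $\emptyset$ and $Z$, they form a lattice $L_H$. Every minimizer $W$ satisfies
$$\rho_Z(W)\le g_H(W)\le g_H(\emptyset)\le2r.$$
Lemma 5 lets us compute the preorder of $L_H$ and the least minimizer of $g_H$.

Let $\mathrm{Split}(Z)$ be the scheme that Lemma 7 gives for the set of all lattices $L_H$.

**Lemma 8.** *Let $Y,Z\subseteq X\subseteq V$. Suppose that $Y$ minimizes $\rho_X$ among the subsets of $X$ that agree with $Y$ outside $Z$. Then $Y\cap Z$ is a union of leaves of $\mathrm{Split}(Z)$.*

*Proof.* Put $S_0=Y\setminus Z$ and $T_0=X\setminus(Y\cup Z)$. It suffices to find a border $H$ for which $\rho_X(S_0\cup W)-g_H(W)$ does not depend on $W\subseteq Z$, since then $Y\cap Z\in L_H$.

The value $\rho_X(S_0\cup W)$ is the rank of the submatrix of $A[Z\cup S_0,Z\cup T_0]$ with rows $W\cup S_0$ and columns $(Z\setminus W)\cup T_0$. Call the rows in $S_0$ and the columns in $T_0$ *outer*. Their restrictions to $Z$ lie in $E$. We modify the matrix, keeping this property and the $Z\times Z$ block, and changing all these ranks by the same constant.

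By elementary operations among the outer rows, arrange that all but at most $r$ of them vanish on $Z$. Call the ones that vanish on $Z$ *null*. Do the same for the outer columns.

Suppose a null row and a null column meet in a $1$. Use the row to clear the other entries of the column, and then delete both. All the ranks drop by one, and no restriction to $Z$ changes. Repeat this as long as possible.

Now the null rows are supported on the at most $r$ non-null outer columns. So all but at most $r$ of them can be deleted without changing any of the ranks. The same holds for the null columns. At most $2r$ outer rows and $2r$ outer columns remain. After padding with zeros, they describe a border. ∎

### 5.2 Reducing the cut-rank

**Lemma 9.** *Let $r=\rho(Z)$ be bounded and greater than $3k$. We can invariantly and efficiently partition $Z$ into boundedly many sets $Q$ with $\rho(Q)<r$.*

*Proof.* Let $\mathcal B$ be the Boolean algebra on $Z$ generated by the least minimizers of $g_H$, over all borders $H$. It has bounded size. Call $W\in\mathcal B$ *good* if $\rho(W)<r$ and $\rho(Z\setminus W)<r$.

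We first show that a good set exists. Choose $B\subseteq V\setminus Z$ indexing a column basis of $A[Z,V\setminus Z]$, so that $|B|=r$. Choose $Y\subseteq V$ with $\rho(Y)\le k$ such that $B_1=B\cap Y$ and $B_2=B\setminus Y$ each have at least $r/3>k$ elements. There is a border $H$ with
$$g_H(W)=\operatorname{rank}A[W\cup B_1,(Z\setminus W)\cup B_2].$$
Since $g_H(Y\cap Z)\le k$, its least minimizer $W$ has $g_H(W)\le k$. Therefore
$$\rho(W)=\operatorname{rank}A[W,(Z\setminus W)\cup B]\le k+|B_1|<r.$$
Symmetrically, $\rho(Z\setminus W)\le k+|B_2|<r$.

Call a good set *optimal* if it minimizes $\rho(W)+\rho(Z\setminus W)$ among good sets. We output the atoms of the family of all optimal sets.

Let $W$ be optimal and let $W\subseteq W'\in\mathcal B$. Applying (1) to $W'$ and $Z\setminus W$ gives
$$\rho(W)+\rho(Z\setminus W')\le\rho(W')+\rho(Z\setminus W).$$
If $\rho(W')<\rho(W)$, then also $\rho(Z\setminus W')<\rho(Z\setminus W)$, contradicting optimality. So $\rho(W')\ge\rho(W)$. Taking $W'=U\cup W$ and using submodularity, we get $\rho(U\cap W)\le\rho(U)$ for every $U\in\mathcal B$.

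By induction, every intersection of one or more optimal sets has cut-rank less than $r$. The optimal sets are closed under complementation in $Z$, so every atom is such an intersection. ∎

### 5.3 Obtaining pieces with short descriptions

A graph can have exponentially many sets of small cut-rank. The next operation breaks any such set into pieces that come from one polynomial-size list. It is needed only for the space bound.

Let $\rho(Z)\le3k$, and let $Z_1,\dots,Z_q$ be the twin classes of $Z$, so that $q\le2^{3k}$. For $u\in Z$, put $m_i(u)=1$ if $u$ has more than $|Z_i|/2$ neighbors in $Z_i$, and $m_i(u)=0$ otherwise. Define a digraph $D_Z$ on $Z$: for $v\in Z_i$ and $u\neq v$, it has an arc $u\to v$ exactly when $A[u,v]\ne m_i(u)$.

This digraph is invariant, and it is a flip of $G[Z]$ with boundedly many colors. Its closed sets form a lattice, whose preorder is given by reachability and is therefore efficiently computable by Lemma 4(a). If $W$ is closed, then $A[W,Z\setminus W]$ has at most $q$ distinct columns. So the lattice has width at most $q$.

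Let $\mathrm{Simplify}(Z)$ be the scheme that Lemma 7 gives for this lattice. Its leaves are the strong components $Q$ of $D_Z$. Each is a difference of two closed sets, so
$$\rho(Q)\le r_0:=3k+2^{3k+1}.\tag{3}$$

**Lemma 10.** *For fixed $k$, we can list in logspace a family $\mathcal S$ of subsets of $V$ that contains every strong component of $D_Z$, for every nonempty $Z$ with $\rho(Z)\le3k$.*

*Proof.* Fix $Z$. It belongs to one of the cubes listed by Lemma 4(b) for $r=3k$. The sets $W_0,P_1,\dots,P_m$ of that cube, together with the rest of $V$, form a partition $\Pi$ of $V$. It has width at most $9k$, and $Z$ is a union of its parts. Let $c$ be its standard coloring. Let $M$ be the corresponding matrix, with unconstrained entries set to $0$.

Let $B\subseteq V\setminus Z$ index a column basis of $A[Z,V\setminus Z]$. Let $V_i$ consist of all vertices of $G$ that have the same adjacency to $B$ as the vertices of $Z_i$. These sets are disjoint, and $V_i\cap Z=Z_i$.

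Call a part $P\in\Pi$ *heavy* if $|P\cap V_i|\ge|Z_i|/2$ for some $i$. At most $2q$ heavy parts lie inside $Z$. Obtain $U$ from $V_1\cup\dots\cup V_q$ by deleting all heavy parts that lie outside $Z$. Then $Z\subseteq U$.

For $u\in U$, with $P=\Pi(u)$, define the integer
$$d_i(u)=|N(u)\cap P\cap V_i|+\sum_C M(c(u),C)\bigl(|Z_i\cap C|-|P\cap V_i\cap C|\bigr),$$
where $C$ ranges over the color classes.

If $u\in Z$, then $P\subseteq Z$, and validity of $c$ gives $d_i(u)=|N(u)\cap Z_i|$.

If $u\in U\setminus Z$, then $P$ is disjoint from $Z$ and is not heavy. In this case
$$\sum_CM(c(u),C)\,|Z_i\cap C|=|N(u)\cap Z_i|\in\{0,|Z_i|\},$$
and $d_i(u)$ differs from this number by at most $|P\cap V_i|<|Z_i|/2$. So $d_i(u)>|Z_i|/2$ exactly when $u$ is adjacent to all of $Z_i$.

Define a digraph $D'$ on $U$ in the same way as $D_Z$, using $V_i$ in place of $Z_i$ and the truth value of $d_i(u)>|Z_i|/2$ in place of $m_i(u)$. By the two cases above, $D'[Z]=D_Z$ and no arc enters $Z$ from $U\setminus Z$. Hence every strong component of $D_Z$ is a strong component of $D'$.

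The digraph $D'$ is a flip of $G[U]$ with boundedly many colors. It is computable in logspace from $G$ and the following $O(\log n)$ bits:

- the index of the cube;
- the set $B$ and the $q$ adjacency vectors that define the sets $V_i$;
- the numbers $|Z_i\cap C|$;
- one vertex from each heavy part inside $Z$.

Enumerate all well-formed data of this kind, whether or not they come from a set $Z$. For each, list the strong components of the resulting flip using Lemma 4(a). ∎

## 6. Invariant balanced splitting

The following proposition is the main step.

**Proposition 11.** *There is a computable $\delta=\delta(k)>0$ with the following property. Given $X\subseteq V$ with $|X|\ge2$ and $\rho(X)$ bounded, we can invariantly and efficiently construct a scheme $\mathrm{Balance}(X)$ on $X$ of bounded width in which every leaf $x$ satisfies*
$$|V_x|\le(1-\delta)|X|,\qquad \mu(x)\,|V_x|\le|X|,\qquad \operatorname{depth}(x)\le7+\log_2\frac{|X|}{|V_x|}.$$

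In this section we write $n=|X|$ and $\kappa=\rho_X$, and all sets are subsets of $X$.

### 6.1 Tight sets

Put $\varepsilon_k=1/3$ and $\varepsilon_{i-1}=\varepsilon_i^4/10^4$ for $i=k,\dots,0$. Let $t\ge0$ be least such that some set $Y$ has $\kappa(Y)\le t$ and $\varepsilon_tn\le|Y|\le n/2$. A balanced cut shows that such a $t\le k$ exists. Let $b$ be the largest size of such a set $Y$. Then no set with $\kappa\le t$ has size strictly between $b$ and $n-b$.

Define
$$\varepsilon=\varepsilon_t,\qquad\gamma=\frac{\varepsilon^2n}{100},\qquad\beta=\frac{\gamma^2}{n}=\varepsilon_{t-1}n,\qquad\lambda=\frac n\gamma .$$
These numbers need not be integers. The number $\lambda$ is bounded, and
$$\gamma\le n/900,\qquad b\ge300\gamma,\qquad\beta\le\gamma/900,\qquad\lambda\beta=\gamma .$$

Call a set *big* if its size is at least $\beta$. By the minimality of $t$,
$$\text{if $Y$ and $X\setminus Y$ are both big, then }\kappa(Y)\ge t.\tag{4}$$
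Call $Y$ *tight* if $Y$ and $X\setminus Y$ are big and $\kappa(Y)\le t$.

**Lemma 12.** *Let $Y$ be tight and let $U$ be arbitrary.*

- *(i) If $U\cap Y$ is big, then $\kappa(U\cup Y)\le\kappa(U)$.*
- *(ii) If $Y\setminus U$ is big, then $\kappa(U\setminus Y)\le\kappa(U)$.*
- *(iii) If $X\setminus(U\cup Y)$ is big, then $\kappa(U\cap Y)\le\kappa(U)$.*
- *(iv) Any union of tight sets, each of size at least $\gamma$, has $\kappa\le2t\lambda$.*

*Proof.* In (i), statement (4) gives $\kappa(U\cap Y)\ge t\ge\kappa(Y)$, and submodularity gives the claim. Parts (ii) and (iii) follow by taking complements.

For (iv), add the sets one at a time. A set whose intersection with the current union is big does not increase $\kappa$, by (i). Any other set increases $\kappa$ by at most $t$ and adds more than $\gamma-\beta\ge\gamma/2$ vertices. This happens at most $2\lambda$ times. ∎

For the rest of this section, (i)–(iv) refer to Lemma 12. We use the invariant families
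$$\mathcal M=\{Y:\kappa(Y)\le t,\ |Y|=b\},\qquad\mathcal F=\{Y:\kappa(Y)\le t,\ n/10\le|Y|\le n/5\},$$
and the sets
$$\Omega_v=\bigcup\{Y\in\mathcal F:v\in Y\},\qquad R=\{v\in X:\Omega_v=X\}.$$
By (iv), $\kappa(\Omega_v)\le2t\lambda$. Every atom of $\mathcal M$ satisfies the same bound, because its complement is a union of members of $\mathcal M$ and complements of members. Lemma 5 lets us compute $t$, $b$, the atoms of $\mathcal M$ and all sets $\Omega_v$ efficiently.

### 6.2 The construction

We use the first of the following four rules that succeeds.

**Rule 1.** This succeeds if some atom of $\mathcal M$ has size at least $\gamma$. Partition $X$ into all such atoms and the remainder.

**Rule 2.** Let $q_0$ be the bound of Lemma 6(c) for partitions of width at most $2t\lambda$. This rule succeeds if the standard coloring of the partition of $X$ into the atoms of $\mathcal M$ has at most $q_0$ classes. Use that partition.

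**Rule 3.** This is attempted only if $|R|\le n/2$ and $\kappa(R)\le2t\lambda$. Group the vertices $v\in X\setminus R$ by the set $\Omega_v$. Let $m$ be the number of groups of maximum size. Build the following scheme.

1. Partition $X$ into a leaf $R$ and the set $X\setminus R$.
2. Make $X\setminus R$ a choice node, with one child for each of the $m$ largest groups.
3. At the child whose group has common set $\Omega$, partition $X\setminus R$ into $\Omega\setminus R$ and $X\setminus(\Omega\cup R)$.
4. Attach $\mathrm{Split}(Z)$ to each of these two parts $Z$. Then attach $\mathrm{Split}(Z')$ to each of its leaves $Z'$.

The rule succeeds if every leaf below the choice node has size at most $\min(n/2,\,n/m)$.

**Rule 4.** Apply Lemma 7 to the lattices of Lemma 13 below.

Say that $Y,Y'\in\mathcal M$ *cross* if $|Y\cap Y'|\ge4\gamma$ and $|Y\setminus Y'|\ge4\gamma$. We show that Rule 4 is available when no two members cross, and that one of Rules 1–3 succeeds otherwise.

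### 6.3 No crossing pair

**Lemma 13.** *Suppose that no two members of $\mathcal M$ cross. Then we can invariantly and efficiently compute fewer than $3/\varepsilon$ lattices on $X$, each of width at most $3t$, whose union has the same atoms as $\mathcal M$.*

*Proof.* Call $Y,Y'\in\mathcal M$ *close* if $|Y\setminus Y'|<4\gamma$. This relation is symmetric because $|Y|=|Y'|$. Members that are not close share fewer than $4\gamma$ vertices. Since $b-8\gamma\ge4\gamma$, closeness is therefore transitive. Call its classes *clusters*. We output the lattice generated by each cluster.

*Number of clusters.* Put $s=\lceil2/\varepsilon\rceil\le3/\varepsilon$. Representatives of $s$ different clusters would cover at least
$$sb-2s^2\gamma\ge2n-0.18\,n>n$$
vertices. So there are fewer than $s$ clusters.

*Width.* Fix a cluster and a member $Y_0$. Any three members of the cluster have a big intersection, and so do their three complements. By (i), the set $Y\cup Y_0$ is tight for every member $Y$. By (iii) and induction, every intersection of such sets is tight. These intersections all contain $Y_0$, so by (i) every union of them has $\kappa\le t$.

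By distributivity, $\kappa(W\cup Y_0)\le t$ for every $W$ in the generated lattice. The same argument, applied to the complements, gives $\kappa(W\cap Y_0)\le t$. Since $W=(W\cap Y_0)\cup((W\cup Y_0)\setminus Y_0)$, we get $\kappa(W)\le3t$.

*Computation.* We find representatives of the clusters one at a time. Let $U$ be the union of those found so far. A member of a represented cluster has more than $b/2$ vertices in $U$. A member of any other cluster has fewer than $12\gamma/\varepsilon<b/2$ vertices in $U$. So Lemma 5 finds a new representative if there is one, and there are boundedly many rounds.

The cluster of $Y_0$ is $\{Y\in\mathcal M:|Y\cap Y_0|>b/2\}$, so Lemma 5 also gives the preorder of its lattice. The resulting set of lattices does not depend on the representatives. ∎

### 6.4 A crossing pair gives a flower

A *flower* is a cyclically ordered partition $(P_0,\dots,P_{p-1})$ of $X$ into $p\ge4$ *petals*, each of size at least $\gamma$, such that every *arc* is tight. An arc is a union of between $1$ and $p-1$ cyclically consecutive petals. We write $P_{[i,j]}=P_i\cup\dots\cup P_j$. Statements about $P_0$ apply to every petal by rotation.

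Since $p\le\lambda$ and $\lambda\beta=\gamma$,
$$\text{every set of size at least $\gamma$ has a big intersection with some petal.}\tag{5}$$

**Lemma 14.** *Given a flower, let $L=\{W\subseteq P_0:\kappa(W\cup P_1)\le t\}$.*

- *(a) $L$ is a lattice on $P_0$.*
- *(b) If $|P_0|\le b-\gamma$ and $Y\in\mathcal M$, then $Y\cap P_0\in L$ or $P_0\setminus Y\in L$.*
- *(c) If $W\in L$ and $|W|,|P_0\setminus W|\ge\gamma$, then $(P_0\setminus W,W,P_1,\dots,P_{p-1})$ is a flower.*

*Proof.* (a) Both $P_1$ and $P_{[0,1]}$ are arcs, so $\emptyset,P_0\in L$. The sets $W\cup P_1$ with $W\in L$ all contain $P_1$ and avoid $P_2$, so (i) and (iii) apply to them.

(b) Both $Y$ and $X\setminus Y$ have at least $\gamma$ vertices outside $P_0$. By (5), there are $i,j\ne0$ such that $Y\cap P_i$ and $P_j\setminus Y$ are big. We may assume $i\ne j$, because any further petal has a big intersection with $Y$ or with its complement. Replacing $Y$ by its complement if necessary, assume $i<j$.

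Add the arc $P_{[1,i]}$ to $Y$, using (i). Remove the arc $P_{[i+1,p-1]}$, using (ii). Then intersect with $P_{[0,1]}$, using (iii); both sets avoid $P_{p-1}$. The result is $(Y\cap P_0)\cup P_1$, and $\kappa$ has not increased.

(c) Up to complementation, the new arcs are $W$ and the sets $W\cup P_{[1,j]}$ with $1\le j\le p-1$. Write $W=(W\cup P_1)\cap P_0$ and use (iii). Write $W\cup P_{[1,j]}=(W\cup P_1)\cup P_{[1,j]}$ and use (i). ∎

**Lemma 15.** *If Rule 1 fails and two members of $\mathcal M$ cross, then there is a flower in which all petals have size less than $3\gamma$.*

*Proof.* Let $Y,Y'$ cross, and put $D=X\setminus(Y\cup Y')$. The four sets
$$Y\cap Y',\qquad Y\setminus Y',\qquad D,\qquad Y'\setminus Y$$
all have size at least $4\gamma$; for $D$, use $|D|=n-2b+|Y\cap Y'|$. By (i)–(iii), they form a flower in this order. Refine it by Lemma 14(c) until no petal can be split.

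We claim that every petal of size at most $b-\gamma$ now has size less than $3\gamma$. Suppose instead that $3\gamma\le|P_0|\le b-\gamma$. Since $P_0$ cannot be split, each $W\in L$ is either *low*, meaning $|W|<\gamma$, or *high*, meaning $|P_0\setminus W|<\gamma$.

The union of two low members has size less than $2\gamma$. It is therefore not high, and so it is low. Hence the union $W^-$ of all low members is low. Likewise, the intersection $W^+$ of all high members is high. The set $W^+\setminus W^-$ has more than $\gamma$ vertices, and no member of $L$ separates two of them. By Lemma 14(b), it lies inside an atom of $\mathcal M$. Then Rule 1 succeeds, a contradiction. This proves the claim.

The three initial petals inside $Y\cup Y'$ have size at most $b-4\gamma$. So all final petals inside $Y\cup Y'$ have size less than $3\gamma$.

Extend the arc $Y'$ by the adjacent petal inside $Y\setminus Y'$. This gives a tight set of size strictly between $b$ and $b+3\gamma$. Its size must be at least $n-b$, so $n-b<b+3\gamma$. Therefore
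$$|D|=n-b-|Y\setminus Y'|<b-\gamma,$$
and the claim applies to the petals inside $D$ as well. ∎

### 6.5 Flowers with small petals

**Lemma 16.** *If there is a flower in which all petals have size less than $3\gamma$, then Rule 2 or Rule 3 succeeds.*

The flower is used only in the analysis. The algorithm never computes it.

*Proof.* Fix such a flower. It has $p\ge300$ petals. Call a set $W\subseteq P_i$ *loose* if $\kappa(W\cup P_j)\le t$ for all $j\ne i$. We start with three observations.

**(L1)** *If $W\subseteq P_0$ and $\kappa(W\cup P_j)\le t$ for one $j$ with $2\le j\le p-2$, then $W$ is loose.*

For $1\le l<j$, add $P_{[l,j]}$ to $W\cup P_j$, using (i). Then intersect with $P_{[0,l]}$, using (iii); both sets avoid $P_{p-1}$. This gives $W\cup P_l$. The case $l>j$ is symmetric.

**(L2)** *The loose subsets of a petal are closed under union and difference. A set whose intersection with every petal is loose has $\kappa\le2t\lambda$.*

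For loose $W,W'\subseteq P_0$, apply (i) to $(W\cup P_2)\cup(W'\cup P_2)$ and (ii) to $(W\cup P_2)\setminus(W'\cup P_3)$. Then use (L1). For the second statement, note that $\kappa(W)\le\kappa(W\cup P_2)+\kappa(P_2)\le2t$ and that $p\le\lambda$.

**(L3)** *Suppose that $\kappa(Y)\le t$, that $1\le i<l<j\le p-1$, and that $P_i\setminus Y$, $P_l\cap Y$ and $P_j\setminus Y$ are big. Then $Y\cap P_0$ is loose.*

Add $P_l$ to $Y$, using (i). Remove $P_{[1,l-1]}$ and $P_{[l+1,p-1]}$, using (ii). This gives $(Y\cap P_0)\cup P_l$, so (L1) applies.

We now distinguish two cases.

**Case 1: some petal is loose (an anemone).** By (L1), every petal not adjacent to a loose petal is loose. Applying this twice shows that all petals are loose.

Let $W$ belong to the lattice $L$ of Lemma 14. The set $P_0\cup P_2$ is tight, and
$$W\cup P_2=\bigl((W\cup P_1)\cup P_{[1,2]}\bigr)\cap(P_0\cup P_2).$$
So $W$ is loose, by (i), (iii) and (L1).

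By Lemma 14(b) and (L2), every member of $\mathcal M$ meets every petal in a loose set. By (L2), the same holds for every Boolean combination of members. Hence every union of atoms of $\mathcal M$ has $\kappa\le2t\lambda$, and Rule 2 succeeds.

**Case 2: no petal is loose (a daisy).** Let $R_i$ be the largest loose subset of $P_i$, which exists by (L2). It is not big, since otherwise (i), applied to $(R_i\cup P_j)\cup P_i$, would show that $P_i$ is loose. So the set $R^*=\bigcup_iR_i$ satisfies $|R^*|<\gamma$ and $\kappa(R^*)\le2t\lambda$.

*Step 1. Every $v$ has $|\Omega_v|\ge n/10$, and every $v\in R^*$ has $\Omega_v=X$.*

Every vertex lies in an arc $I$ with $n/10\le|I|<n/10+3\gamma$, and such an arc belongs to $\mathcal F$. Moreover, $I\cup R_i\in\mathcal F$ for every $i$. Indeed, its size is at most $n/10+4\gamma\le n/5$. If $P_i\not\subseteq I$, write it as $I\cup(R_i\cup P_j)$ for a petal $P_j\subseteq I$ and use (i). Both statements follow.

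*Step 2. Every $v\notin R^*$ has $|\Omega_v|\le n/2$.*

Say $v\in P_0$, and let $v\in Y\in\mathcal F$. Then $Y\cap P_0$ is not loose. Let $i$ and $j$ be the least and greatest indices $l\in\{1,\dots,p-1\}$ for which $P_l\setminus Y$ is big. They exist by (5).

For $i<l<j$, the set $Y\cap P_l$ is not big, by (L3). Hence $P_l\setminus Y$ is big for all $i\le l\le j$.

Now fix $l$ with $i<l<j$. The set $Y$ has at least $n/10-9\gamma\ge\gamma$ vertices outside $P_{[l-1,l+1]}$, so it has a big intersection with a petal outside this arc. Also, $P_{l-1}\setminus Y$ and $P_{l+1}\setminus Y$ are big. Applying (L3) with $P_l$ in the role of $P_0$ gives $Y\cap P_l\subseteq R_l$. Therefore
$$Y\subseteq R^*\cup P_0\cup P_{[1,i]}\cup P_{[j,p-1]}.$$

The petals $P_1,\dots,P_{i-1}$ together have fewer than $\gamma$ vertices outside $Y$. So $|P_{[1,i]}|\le n/5+4\gamma$, and likewise $|P_{[j,p-1]}|\le n/5+4\gamma$. As $Y$ varies, the arcs $P_{[1,i]}$ are nested, and so are the arcs $P_{[j,p-1]}$. Hence
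$$|\Omega_v|\le\gamma+3\gamma+2(n/5+4\gamma)\le n/2 .$$

Steps 1 and 2 give $R=R^*$, so Rule 3 is attempted. They also show that every set $\Omega$ used by the rule has size between $n/10$ and $n/2$. It remains to bound the sizes of the leaves. We use the following consequence of (4) and Lemma 8.

> $(\ast)$ If $Y$ is tight, and $Y\setminus Z$ and $X\setminus(Y\cup Z)$ are big, then $Y$ separates no two vertices in the same leaf of $\mathrm{Split}(Z)$.

*Step 3. The first application of Split separates the petals.*

Let $Z$ be $\Omega\setminus R$ or $X\setminus(\Omega\cup R)$. Then $|X\setminus Z|\ge n/10\ge4\gamma$. Applying (5) twice, we find two different petals, say $P_0$ and $P_j$, such that $P_0\setminus Z$ and $P_j\setminus Z$ are big.

So $(\ast)$ applies to every arc that contains $P_0$ and avoids $P_j$. Such an arc can end at any petal boundary on each of the two routes from $P_0$ to $P_j$. Hence these arcs separate any two petals. It follows that every leaf $Z'$ of $\mathrm{Split}(Z)$ lies inside a petal, and so $|Z'|<3\gamma\le n/2$.

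*Step 4. The second application of Split separates the groups.*

Since $|Z'|<3\gamma$, statement $(\ast)$ applies to $Z'$ and every $Y\in\mathcal F$. So all vertices $v$ in a leaf of $\mathrm{Split}(Z')$ belong to the same members of $\mathcal F$, and they have the same set $\Omega_v$. The leaf therefore lies inside one group. There are $m$ disjoint groups of maximum size, so every group has size at most $n/m$. Thus Rule 3 succeeds. ∎

*Proof of Proposition 11.* If Rules 1–3 all fail, then no two members of $\mathcal M$ cross, by Lemmas 15 and 16. So Rule 4 is available. Every test and every output is invariant and efficiently computable.

The width is bounded in all four cases. Rule 1 uses at most $\lambda$ atoms, each with $\kappa\le2t\lambda$. For Rule 2, use Lemma 6(a). For Rule 3, use the bounds on $\kappa(R)$ and $\kappa(\Omega)$, followed by Lemma 7 twice. For Rule 4, use Lemmas 13 and 7.

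Every leaf has size at most $n-\gamma$. Under Rule 1, the atoms have size at most $n-b$ and the remainder has size at most $n-\gamma$. Under Rules 2 and 4, the leaves are atoms of $\mathcal M$. Under Rule 3, they have size at most $n/2$. So we may take $\delta=\varepsilon_0^2/100$.

Only Rule 3 creates a choice node, and its success condition gives $\mu(x)|V_x|\le n$. The depth bound follows from Lemma 7. ∎

## 7. Proof of Theorem 3

From now on $n=|V|$ again. For a set $X$ with $|X|\ge2$ and $\rho(X)\le r_0$, define a scheme $\mathrm{Phase}(X)$ in three steps.

1. Construct $\mathrm{Balance}(X)$.
2. Apply Lemma 9 to every leaf of cut-rank greater than $3k$, and repeat until no such leaf remains. The cut-ranks are bounded and decrease in each round, so there are boundedly many rounds.
3. Attach $\mathrm{Simplify}(Z)$ to every leaf $Z$.

This construction is invariant and efficient, and it has bounded width. By (3), its leaves again have cut-rank at most $r_0$. They also belong to the family $\mathcal S$ of Lemma 10.

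Start with $V$, and keep attaching $\mathrm{Phase}(X)$ to every leaf $X$ that is not a singleton. The resulting scheme is invariant. Its width is bounded, because every phase starts from the same bound $r_0$.

**Depth and size.** Sizes shrink by a factor of at most $1-\delta$ in each phase, so a path from the root meets $O_k(\log n)$ phases. A phase leading from $X$ to $X'$ adds at most $O_k(1)+\log_2(|X|/|X'|)$ to the depth. It multiplies the multiplicity by at most $|X|/|X'|$. By telescoping, the depth is $O_k(\log n)$ and all multiplicities are at most $n$.

Fix a vertex $v$. Walk down from the root, following $v$ at partition nodes and taking a uniformly random child at choice nodes. Each leaf $x$ with $V_x=\{v\}$ is reached with probability $1/\mu(x)\ge1/n$. So there are at most $n$ such leaves, and at most $n^2$ leaves in total.

**Time.** The scheme has $O_k(n^2\log n)$ nodes, and each phase takes time $f(k)n^{O(1)}$.

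**Space.** Consider the list of the schemes $\mathrm{Phase}(X)$ for all $X\in\mathcal S\cup\{V\}$ with $|X|\ge2$ and $\rho(X)\le r_0$. By Lemma 10, this list is computable in logspace, so we may treat it as an input.

An *address* is a triple $(v,z,d)$, where $v\in V$, $0\le z<n$, and $d$ is a depth. It describes a walk of $d$ steps from the root, according to these rules.

- At a partition node, move to the child containing $v$.
- At a choice node with $m$ children, move to child number $z\bmod m$, and replace $z$ by $\lfloor z/m\rfloor$.
- On reaching a non-singleton leaf of a phase, look up its set in the list and continue from the root of that phase.

The walk stores only a position in the list and a few counters. Every node has an address, because multiplicities are at most $n$. Two addresses denote the same node exactly when their walks agree step by step, which can be tested in logspace. We name each node by its first address, and output its kind, its set and its parent. ∎

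## 8. From the scheme to a canonical labeling

*Proof of Theorem 1.* Take the scheme of Theorem 3. We turn it into a labeled acyclic digraph that records the edges of $G$ without naming any vertices. A *numbering* of $q$ classes is a bijection from the classes to $\{1,\dots,q\}$. There are four types of nodes, and the type is part of the label.

1. There is a node $[x,\pi]$ for every scheme node $x$ and every numbering $\pi$ of the twin classes of $V_x$. If $x$ is a leaf, this node is a leaf labeled with the input color of its vertex. If $x$ is a choice node, the children are the nodes $[y,\pi]$ for the children $y$ of $x$. If $x$ is a partition node, the children are the nodes $[x,\pi,\sigma]$, where $\sigma$ ranges over the numberings of the standard coloring of its partition.
2. The node $[x,\pi,\sigma]$ is labeled with the matrix $M$ of that coloring, indexed according to $\sigma$, with unconstrained entries set to $0$. Its children are the nodes $[x,\pi,\sigma,y]$ for the children $y$ of $x$.
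3. The children of $[x,\pi,\sigma,y]$ are the nodes $[x,\pi,\sigma,y,\pi']$, where $\pi'$ ranges over the numberings of the twin classes of $V_y$.
4. The node $[x,\pi,\sigma,y,\pi']$ has the single child $[y,\pi']$. Its label lists two numbers for each twin class $K$ of $V_y$, in the order $\pi'$. The first is the $\pi$-number of the twin class of $V_x$ that contains $K$. The second is the least $\sigma$-number of a color that occurs in $K$.

The set $V$ has only one twin class, so the root of the scheme gives a single root node. By Lemma 6(c), the digraph is only a bounded factor larger than the scheme. It has depth $O_k(\log n)$, and it is invariant and efficiently computable. Let $T^*$ be its unfolding into a labeled tree.

A *selection* is obtained from $T^*$ by keeping one child at each internal node of type 1 or 3, and all children elsewhere. The leaves of a selection correspond bijectively to the vertices of $G$.

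The labels of a selection determine $G$. To see this, consider two leaves $u,v$. Their lowest common ancestor is a node $[x,\pi,\sigma]$. Following the type 4 labels upward from $u$ gives the number of its twin class in each successive set. The last such label gives the color of a vertex $u'$ that is a twin of $u$ in its part of the partition at $x$. In the same way we get the color of a twin $v'$ of $v$. The two parts are different, so $A[u,v]=A[u',v']$, and this value is the corresponding entry of $M$.

Suppose that the children in $T^*$ have been ordered so that isomorphic graphs give isomorphic ordered labeled trees. Take the selection that always keeps the first child, and number the vertices by the order of its leaves. By the previous paragraph, the relabeled colored graph depends only on the ordered labeled tree. So this numbering is a canonical labeling. It remains to compute such an ordering.

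For (a), a node of $T^*$ is described by a node of the scheme, together with a bounded amount of information for each of its $O_k(\log n)$ ancestors. So $T^*$ has polynomial size and is computable in logspace. Now apply (E3).

For (b), we work on the digraph without unfolding it. Process its nodes in order of increasing height. Sort the nodes of each height by their label and by the sorted list of the indices of their children. Assign new consecutive indices in this order, giving equal indices to ties. By induction, the indices are invariant, and two nodes have the same index exactly when their unfoldings are isomorphic. Ordering children by index, with ties broken arbitrarily, gives the required ordering. The selection has $O_k(n\log n)$ nodes, so the total time is $f(k)n^{O(1)}$. ∎

*Proof of Corollary 2.* To obtain a rank decomposition, take the scheme of Theorem 3 and keep one child at every choice node. Replace every partition node by a binary tree on its children, and suppress nodes with only one child. Every resulting cut has rank at most twice the width of the scheme.

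For uncolored graphs, the selection computed above is an ordered tree over a bounded alphabet. Adjacency of two leaves is decided by a finite-state computation along the paths to their lowest common ancestor, so it is definable in monadic second-order logic. Counting modulo a constant is also definable on ordered trees. Hence a fixed counting monadic second-order sentence about $G$ translates into a fixed monadic second-order sentence about the tree, with its parent and next-sibling relations. This structure has bounded treewidth, and fixed monadic second-order sentences can be evaluated in logspace on structures of bounded treewidth [EJT].

For recognition, run the algorithm on an arbitrary graph, stopping it if it exceeds its space or time bound. Check that its output is a tree over the same alphabet that encodes $G$. If this fails, the rank-width exceeds $k$. Otherwise, evaluate the counting monadic second-order sentence that defines rank-width at most $k$ [CO].

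Finally, comparing canonical forms decides isomorphism in logspace. Trees have rank-width at most $1$, and tree isomorphism is $\mathsf L$-hard [JKMT]. ∎
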